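\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Graphs with large approximate $\ell_p$-dimension]{Unavoidable subdivisions for graphs with large approximate $\ell_p$-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{$\eps$-approximate $\ell_p$-dimension} of a graph $G$ is the least $k$ such that, however the vertices of $G$ are placed in the unit ball of $\ell_p$, the length of every edge can be reproduced in $\ell_p^k$ up to an error of $\eps$. For $\eps=0$ this is the $\ell_p$-dimension, which for $p\in\{2,\infty\}$ is unbounded already on planar graphs.

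We show that all the obstructions to the exact problem disappear when $\eps>0$. For every $p\in[1,\infty]$, the approximate $\ell_p$-dimension is bounded on every class of graphs that excludes a subdivision of a fixed graph. For graphs of maximum degree $\Delta$ and $p=2$ it is $O(\eps^{-2}\log\Delta)$. This is a Johnson--Lindenstrauss lemma in which the degree replaces the number of points, and it answers a question of Jain and Tu. The main tool is a selection theorem: if every vertex is given a subset of $\RR^M$ of Gaussian measure at least $1/2$, then one can pick a point from each set so that the points of adjacent vertices are at distance $O(\sqrt{\log\Delta})$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that the vertices of a graph $G$ have been placed in $\ell_p^N=(\RR^N,\|\cdot\|_p)$, where $N$ may be very large. How many dimensions are needed to reproduce the lengths of the edges? The least number that suffices for all placements is the \emph{$\ell_p$-dimension} $f_p(G)$. It is at most $\binom{|V(G)|}{2}$ by a theorem of Ball~\cite{Ball}, and Belk and Connelly~\cite{BC} observed that $f_2(G)$ is at most the treewidth of $G$. Fiorini, Huynh, Joret, and Muller~\cite{FHJM} determined the minor-closed classes on which $f_p$ is bounded, for $p\in\{2,\infty\}$. The unavoidable minors are the grids when $p=2$, and four families of graphs of bounded treewidth when $p=\infty$.

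These lower bounds depend on knowing the edge lengths with unlimited precision. For grids, for instance, most vertices are forced to be the exact midpoint of two others. In this paper we ask which graphs still need many dimensions when a small error is allowed.

All graphs are finite and simple, $\NN$ is the set of positive integers, and $[k]=\{1,\dots,k\}$. For $p\in[1,\infty]$ and $\eps>0$, the \emph{$\eps$-approximate $\ell_p$-dimension} $f_p^\eps(G)$ is the least $k\in\NN$ with the following property. For every $N$ and all points $x_v$, $v\in V(G)$, in the unit ball of $\ell_p^N$, there is a map $\phi:V(G)\to\RR^k$ such that
\[
\bigl|\,\|\phi(u)-\phi(v)\|_p-\|x_u-x_v\|_p\,\bigr|\le\eps\qquad\text{for all }uv\in E(G).
\]
By compactness, $f_p^\eps(G)$ tends to $f_p(G)$ as $\eps\to0$.

The Johnson--Lindenstrauss lemma~\cite{JL} gives $f_2^\eps(G)=O(\eps^{-2}\log n)$ for all $n$-vertex graphs. The general theorem on approximate rank reduction in semidefinite programming~\cite{SYZ} is likewise logarithmic in the number of constraints. Bounded rank is known to suffice for approximating a single linear objective~\cite{MMMO}, but this does not control every edge.

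Whether $n$ can be replaced by a local parameter has been studied in several forms, starting with Abraham, Bartal, and Neiman~\cite{ABN}. For Euclidean point sets and multiplicative error $1+\eps$, the answers have been negative. Schechtman and Shraibman~\cite{SS} showed that $\Omega(\log n)$ dimensions may be needed on graphs of bounded degree if the embedding must not contract any pair. Jain and Tu~\cite{JT} recently removed that assumption, using graphs of maximum degree $3$. The ratio of the largest to the smallest distance in their examples grows with $n$, and they ask whether both this ratio and the degree can be kept bounded. As far as we know, no bound on $f_2^\eps$ independent of $n$ was available even for cubic graphs.

Our main result holds for all $p$ and needs only one unavoidable configuration.

\begin{theorem}\label{thm:main}
For all $p\in[1,\infty]$, $\eps>0$, and $t\in\NN$, there is an integer $g_{\ref{thm:main}}(p,\eps,t)$ such that every graph $G$ with $f_p^\eps(G)>g_{\ref{thm:main}}(p,\eps,t)$ contains a subdivision of $K_t$.
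\end{theorem}

Complete graphs have unbounded approximate dimension (Lemma~\ref{lem:complete}). We therefore obtain the following characterization, which applies in particular to minor-closed classes.

\begin{corollary}
Let $p\in[1,\infty]$ and $0<\eps\le1/4$, and let $\cC$ be a class of graphs closed under topological minors. Then $f_p^\eps$ is bounded on $\cC$ if and only if $\cC$ is not the class of all graphs.
\end{corollary}

The heart of Theorem~\ref{thm:main} is the case of bounded degree, where the graph may be an expander and so cannot be cut into simple pieces. Here we obtain the best possible dependence on the degree.

\begin{theorem}\label{thm:degree}
Let $\Delta\ge2$ and $0<\eps\le1$. Every graph $G$ of maximum degree at most $\Delta$ satisfies
\[
f_2^\eps(G)\le 800\,\eps^{-2}\ln\Delta .
\]
Moreover, for every $p\in[1,\infty)$ we have $f_p^\eps(G)\le c\ln\Delta$, where $c$ depends only on $p$ and $\eps$.
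\end{theorem}

It follows that examples of the kind asked for by Jain and Tu do not exist for Euclidean dimension reduction. In fact, only the lengths of the edges matter.

\begin{corollary}\label{cor:mult}
Let $A\ge1$ and $0<\eps\le 1$. Let $G$ be a graph with no subdivision of $K_t$, and let $x_v$, $v\in V(G)$, be points of a Euclidean space with $1\le\|x_u-x_v\|_2\le A$ for all $uv\in E(G)$. Then there is a map $\phi:V(G)\to\RR^k$, with $k$ depending only on $t$, $A$, and $\eps$, such that
\[
1-\eps\le\frac{\|\phi(u)-\phi(v)\|_2}{\|x_u-x_v\|_2}\le1+\eps\qquad\text{for all }uv\in E(G).
\]
If $G$ has maximum degree at most $\Delta\ge 2$, then we may take $k=O(A^2\eps^{-3}\log\Delta)$.
\end{corollary}

By the examples in~\cite{JT}, the dependence on $A$ cannot be removed.

Some sparsity assumption is necessary in Theorem~\ref{thm:main}. An \emph{$r$-subdivision} of a graph is obtained by replacing each edge with a path having at most $r$ edges. A class $\cC$ has \emph{bounded expansion} if, for every $r$, the graphs that have an $r$-subdivision contained in a member of $\cC$ have bounded average degree. Classes that exclude a subdivision of $K_t$ have bounded expansion. See~\cite{NO} for this fact and for equivalent definitions.

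\begin{theorem}\label{thm:expansion}
Let $\cC$ be any class of graphs and let $p\in[1,\infty]$. If $f_p^\eps$ is bounded on $\cC$ for every $\eps>0$, then $\cC$ has bounded expansion. For $p=\infty$, the converse also holds.
\end{theorem}

We do not know whether the converse holds for finite $p$.

Our upper bounds for finite $p$ rest on the following theorem, which may be of independent interest. We write $\gamma$ for the standard Gaussian measure on $\RR^M$, and $\|\cdot\|$ for the Euclidean norm.

\begin{theorem}\label{thm:selection}
Let $G$ be a graph of maximum degree at most $\Delta\ge2$. For each $v\in V(G)$, let $K_v\subseteq\RR^M$ be a Borel set with $\gamma(K_v)\ge1/2$. Then there are points $y_v\in K_v$ such that
\[
\|y_u-y_v\|\le20\sqrt{\ln\Delta}\qquad\text{for all }uv\in E(G).
\]
\end{theorem}

Gaussian concentration and a union bound give such a statement with $|V(G)|$ in place of $\Delta$. The Lov\'asz Local Lemma does not seem to help, since the sets $K_v$ are not assumed to be independent in any way.

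The paper is organized as follows. Section~\ref{sec:euclid} proves Theorem~\ref{thm:selection} and the Euclidean part of Theorem~\ref{thm:degree}. Section~\ref{sec:alternative} reduces the case of finite $p$ to a sampling problem for random colorings, and Section~\ref{sec:certificates} contains the lower bounds. We solve the sampling problem for graphs of bounded degree in Section~\ref{sec:degree}, and show in Section~\ref{sec:sums} that it behaves well under clique-sums. Section~\ref{sec:finish} combines these results with the structure theorem of Grohe and Marx, and treats $p=\infty$.

\section{The Euclidean case}\label{sec:euclid}

To prove Theorem~\ref{thm:selection}, we let all vertices follow one and the same random walk, except that each vertex refuses to move in two directions. These directions are chosen so that the quantities we want to control do not change to first order. Their evolution then becomes deterministic as the step size tends to zero, and no union bound has to be paid for.

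Walking orthogonally to a few constraints is a familiar idea in discrepancy theory~\cite{BF,Bansal,LM}. The difference here is that many coupled walks are run at once, each with its own constraints. The standard probabilistic inequalities that we use can be found in~\cite{BLM}.

\begin{lemma}\label{lem:walk}
Let $\Psi_1,\dots,\Psi_s:[0,T]\times\RR^n\to\RR$ be smooth functions whose partial derivatives of orders $1$, $2$, and $3$ are bounded, and let $b_1,\dots,b_s:[0,T]\to\RR$ be continuous. Suppose that for each $(t,Y)$ there is a random vector $\zeta\in\RR^n$, taking finitely many values and bounded independently of $(t,Y)$, such that for all $\alpha\in[s]$,
\begin{enumerate}[(i)]
\item $\ip{\nabla\Psi_\alpha(t,Y)}{\zeta}=0$ for every value of $\zeta$, and
\item $\partial_t\Psi_\alpha(t,Y)+\frac12\EE\,\nabla^2\Psi_\alpha(t,Y)[\zeta,\zeta]\le b_\alpha(t)$,
\end{enumerate}
where $\nabla$ is taken with respect to $Y$. Then for every $\eta>0$ there is $Y\in\RR^n$ with
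\[
\Psi_\alpha(T,Y)\le\Psi_\alpha(0,0)+\int_0^Tb_\alpha(t)\,dt+\eta\qquad\text{for all }\alpha\in[s].
\]
\end{lemma}
\begin{proof}
Let $m\in\NN$, $h=T/m$, and $t_i=ih$. Set $Y_0=0$ and $Y_{i+1}=Y_i+\sqrt h\,\zeta_i$, where, conditionally on the past, $\zeta_i$ is distributed as the random vector associated with $(t_i,Y_i)$. By Taylor's theorem and (i),
\[
\Psi_\alpha(t_{i+1},Y_{i+1})-\Psi_\alpha(t_i,Y_i)
=h\Bigl(\partial_t\Psi_\alpha+\tfrac12\nabla^2\Psi_\alpha[\zeta_i,\zeta_i]\Bigr)+O(h^{3/2}),
\]
where the derivatives are evaluated at $(t_i,Y_i)$ and the implied constant does not depend on $m$. By (ii), the right-hand side is at most $hb_\alpha(t_i)+hX_{\alpha,i}+O(h^{3/2})$, where $X_{\alpha,0},X_{\alpha,1},\dots$ are uniformly bounded martingale differences. The sum $\sum_{i<m}hX_{\alpha,i}$ has mean zero and variance $O(h)$. Thus, as $m\to\infty$, the probability that all $s$ of these sums are at most $\eta/2$ tends to $1$. Summing over $i$, we see that some outcome of $Y_m$ is as required when $m$ is large.
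\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:selection}]
We may assume that $G$ has no isolated vertices. A \emph{state} $Y$ consists of a point $y_v\in\RR^M$ for each vertex $v$ and an auxiliary point $z_e\in\RR^M$ for each edge $e$. Let $Z$ be a standard Gaussian vector in $\RR^M$, let $\delta_v(y)$ be the distance from $y$ to $K_v$, and put $\theta=\sqrt{2\ln\Delta}$ and $\rho(w)=\sqrt{1+\|w\|^2}$. Fix $T<1$. We apply Lemma~\ref{lem:walk} to the functions
\[
F_v(t,Y)=\EE\,\delta_v\bigl(y_v+\sqrt{1-t}\,Z\bigr)
\qquad\text{and}\qquad
H_v(Y)=\frac1\theta\ln\sum_{e\ni v}\exp\bigl(\theta\rho(y_v-z_e)\bigr),
\]
for $v\in V(G)$. Since $\delta_v$ is $1$-Lipschitz and $T<1$, these functions are smooth, with bounded derivatives of orders $1$ to $3$. We regard $\nabla F_v$ and $\nabla^2F_v$ as derivatives with respect to $y_v$.

\medskip\noindent\textbf{The step.}
Fix $(t,Y)$. For $e\ni v$, let $n_{v,e}=\nabla\rho(y_v-z_e)$, which is a multiple of $y_v-z_e$ of norm at most $1$. Let $w_{v,e}$ be proportional to $\exp(\theta\rho(y_v-z_e))$, normalized so that $\sum_{e\ni v}w_{v,e}=1$. Define orthogonal projections of rank at most $2$ as follows:
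\begin{itemize}
\item for a vertex $v$, $Q_v$ projects onto the span of $\nabla F_v$ and $\sum_{e\ni v}w_{v,e}n_{v,e}$;
\item for an edge $e=uv$, $Q_e$ projects onto the span of $y_u-z_e$ and $y_v-z_e$.
\end{itemize}
Choose a single vector $g\in\{-1,1\}^M$ uniformly at random. The step $\zeta$ moves $y_v$ by $(I-Q_v)g$ and $z_e$ by $(I-Q_e)g$. Thus it moves $y_v-z_e$ by $\zeta_{v,e}=(Q_e-Q_v)g$.

\medskip\noindent\textbf{The functions $F_v$.}
Condition (i) holds by the choice of $Q_v$. Gaussian integration by parts gives
\[
\nabla^2F_v[a,a]=(1-t)^{-1/2}\,\EE\Bigl(\ip{\nabla\delta_v(y_v+\sqrt{1-t}\,Z)}{a}\ip{Z}{a}\Bigr),
\]
so $\nabla^2F_v$ has operator norm at most $(1-t)^{-1/2}$. Also, $\partial_tF_v=-\frac12\tr\nabla^2F_v$ by the heat equation. Since $\EE\,gg^{\mathsf T}=I$, the left-hand side of (ii) equals
\[
-\tfrac12\tr\nabla^2F_v+\tfrac12\tr\bigl((I-Q_v)\nabla^2F_v\bigr)=-\tfrac12\tr\bigl(Q_v\nabla^2F_v\bigr)\le(1-t)^{-1/2}.
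\]
The integral of this bound over $[0,T]$ is at most $2$. Finally, $\delta_v(Z)$ has variance at most $1$ by the Gaussian Poincar\'e inequality, and it vanishes with probability at least $1/2$. Hence $F_v(0,0)=\EE\,\delta_v(Z)\le\sqrt2$.

\medskip\noindent\textbf{The functions $H_v$.}
Since $n_{v,e}$ is in the range of $Q_e$,
\begin{equation}\label{eq:first}
\ip{n_{v,e}}{\zeta_{v,e}}=\ip{n_{v,e}}{(I-Q_v)g}.
\end{equation}
Therefore $\ip{\nabla H_v}{\zeta}=\ip{\sum_ew_{v,e}n_{v,e}}{(I-Q_v)g}=0$, which is (i). Differentiating twice and using $\nabla^2\rho\preceq I$, we obtain
\[
\nabla^2H_v[\zeta,\zeta]\le\sum_{e\ni v}w_{v,e}\Bigl(\|\zeta_{v,e}\|^2+\theta\ip{n_{v,e}}{\zeta_{v,e}}^2\Bigr).
\]
Here $\EE\|\zeta_{v,e}\|^2=\tr\bigl((Q_e-Q_v)^2\bigr)\le\tr Q_e+\tr Q_v\le4$, and $\EE\ip{n_{v,e}}{\zeta_{v,e}}^2\le1$ by~\eqref{eq:first}. So (ii) holds with the bound $2+\theta/2$. Moreover, $H_v(0)\le1+(\ln\Delta)/\theta=1+\theta/2$.

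\medskip
Lemma~\ref{lem:walk} now yields a state in which, for all $v$ and all $e\ni v$,
\begin{align*}
\delta_v(y_v)&\le F_v(T,Y)+\sqrt{(1-T)M}\le\sqrt2+2+\eta+\sqrt{(1-T)M},\\
\|y_v-z_e\|&\le H_v(Y)\le3+\theta+\eta .
\end{align*}
Take $T$ close to $1$ and $\eta$ small, so that $\delta_v(y_v)<7/2$ and $\eta\le1/2$. Replace each $y_v$ by a point of $K_v$ at distance at most $7/2$ from it. The points of adjacent vertices are then at distance at most $14+2\theta\le20\sqrt{\ln\Delta}$.
\end{proof}

We can now prove the first part of Theorem~\ref{thm:degree}. Each vertex will use its own Johnson--Lindenstrauss matrix.

\begin{lemma}\label{lem:JL}
If $G$ has maximum degree at most $\Delta\ge2$ and $0<\eps\le1$, then $f_2^\eps(G)\le800\,\eps^{-2}\ln\Delta$.
\end{lemma}
\begin{proof}
Let $x_v$, $v\in V(G)$, be points in the unit ball of $\ell_2^N$, and let $k=\lceil784\,\eps^{-2}\ln\Delta\rceil$. Let $K_v$ be the set of $k\times N$ matrices $L$ such that
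\[
\bigl|\,\|L(x_u-x_v)\|-\sqrt k\,\|x_u-x_v\|\,\bigr|\le4\sqrt{\ln\Delta}\,\|x_u-x_v\|
\]
for all neighbors $u$ of $v$. A standard Gaussian vector $Z\in\RR^k$ satisfies $\bigl|\|Z\|-\sqrt k\bigr|\le1+s$ with probability at least $1-2e^{-s^2/2}$. For $s=\sqrt{2\ln(4\Delta)}$ we have $1+s\le4\sqrt{\ln\Delta}$, so a union bound over the neighbors of $v$ gives $\gamma(K_v)\ge1/2$.

By Theorem~\ref{thm:selection}, there are matrices $L_v\in K_v$ such that $L_u-L_v$ has Frobenius norm at most $20\sqrt{\ln\Delta}$ for all $uv\in E(G)$. Let $\phi(v)=L_vx_v/\sqrt k$. Then
\[
\sqrt k\,\bigl(\phi(u)-\phi(v)\bigr)=L_v(x_u-x_v)+(L_u-L_v)x_u .
\]
Since $\|x_u-x_v\|\le2$ and $\|x_u\|\le1$, the error on the edge $uv$ is at most $28\sqrt{(\ln\Delta)/k}\le\eps$.
\end{proof}

Corollary~\ref{cor:mult} follows from Theorem~\ref{thm:main}, Lemma~\ref{lem:JL}, and the next lemma.

\begin{lemma}
In Corollary~\ref{cor:mult} one may take $k=f_2^{\eps'}(G)$, where $\eps'=\eps^{3/2}/(2A)$.
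\end{lemma}
\begin{proof}
Let $R=A/\sqrt\eps$. The Gaussian kernel is positive semidefinite~\cite{Schoenberg}, so there are vectors $x'_v$ with $\ip{x'_u}{x'_v}=R^2\exp\bigl(-\|x_u-x_v\|^2/(2R^2)\bigr)$ for all $u,v$. These vectors have norm $R$. If $d=\|x_u-x_v\|\le A$, then
\[
d^2\ge\|x'_u-x'_v\|^2=2R^2\bigl(1-e^{-d^2/(2R^2)}\bigr)\ge d^2(1-\eps/4).
\]
Apply the definition of $f_2^{\eps'}$ to the points $x'_v/R$, and scale back by $R$. This adds an error of at most $R\eps'=\eps/2$ to each edge, and all edges have $d\ge1$.
\end{proof}

\section{Alternative view of approximate $\ell_p$-dimension}\label{sec:alternative}

For $p\ne2$ we cannot use linear maps, and we sample coordinates instead.

Let $\Sigma$ be a finite set and let $\xi$ be a random map from $V(G)$ to $\Sigma$, with an arbitrary distribution. An \emph{$\eps$-sample} of $\xi$ of \emph{size} $k$ is a sequence of maps $\xi_1,\dots,\xi_k:V(G)\to\Sigma$ with the following property. If $J\in[k]$ is uniformly random, then for every clique $Q$ of $G$ the distributions of $\xi_J|_Q$ and $\xi|_Q$ are at total variation distance at most $\eps$. The maps $\xi_j$ need not belong to the support of $\xi$, and this freedom is essential.

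A class $\cC$ is \emph{samplable} if for all $\Sigma$ and $\eps>0$ there is $k$ such that, for every $G\in\cC$, every random map $V(G)\to\Sigma$ has an $\eps$-sample of size $k$. If $\cC$ is samplable, then so is the class of all subgraphs of members of $\cC$, and so is the class of all disjoint unions of members of $\cC$. Repeating a sample multiplies its size without changing its distribution, so the union of two samplable classes is samplable as well. We use these facts without further mention.

\begin{lemma}\label{lem:alphabet}
For all $p\in[1,\infty)$ and $\eta>0$, there is a finite set $\Sigma\subseteq\RR$ with the following property. For all points $x_v$, $v\in V$, in the unit ball of $\ell_p^N$, with $V$ finite, there is a random map $\xi:V\to\Sigma$ such that
\[
\bigl|\,\EE|\xi(u)-\xi(v)|^p-\|x_u-x_v\|_p^p\,\bigr|\le\eta\qquad\text{for all }u,v\in V.
\]
\end{lemma}
\begin{proof}
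We use parameters $B>L>1$ and $\theta\in(0,1)$, depending only on $p$ and $\eta$.

First we split the coordinates, so that the non-zero entries of each coordinate have comparable sizes. Pick $s\in[0,1]$ uniformly at random, and call the intervals $[B^{j+s},B^{j+s+1})$, $j\in\mathbb Z$, \emph{bands}. For $\alpha=(i,j)$, let $c_\alpha=B^{j+s}$. Let $x'_v(\alpha)=x_v(i)$ if $|x_v(i)|$ is in the $j$th band, and $x'_v(\alpha)=0$ otherwise. Discard the indices $\alpha$ at which all $x'_v$ vanish. Then $c_\alpha\le1$ for all remaining $\alpha$, and $\|x'_v\|_p=\|x_v\|_p$.

Let $a=x_u(i)$ and $b=x_v(i)$, where $|a|\ge|b|$, say. The contribution of $i$ to $\|x'_u-x'_v\|_p^p$ is $|a-b|^p$ if $|a|$ and $|b|$ are in the same band, and $|a|^p+|b|^p$ otherwise. If $|b|\le|a|/L$, these two numbers differ by at most $p2^p|a|^p/L$. If $|b|>|a|/L$, they differ by at most $2^p|a|^p$, and the second case has probability at most $\ln L/\ln B$. Summing over $i$ gives
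\[
\bigl|\,\EE\|x'_u-x'_v\|_p^p-\|x_u-x_v\|_p^p\,\bigr|\le2^{p+1}\Bigl(\frac pL+\frac{\ln L}{\ln B}\Bigr).
\]
We choose $L$ and then $B$ so that this is at most $\eta/3$.

Next, condition on $s$, order the indices $\alpha$, and mark each $\alpha$ independently with probability $\theta c_\alpha^p$. Let $\xi(v)=\theta^{-1/p}x'_v(\alpha)/c_\alpha$, where $\alpha$ is the first marked index with $x'_v(\alpha)\ne0$. If there is no such index, let $\xi(v)=0$. Note that $|\xi(v)|\le\theta^{-1/p}B$.

Fix $u$ and $v$, and let $S$ be the set of indices at which $x'_u$ or $x'_v$ is non-zero. Then $\sum_{\alpha\in S}c_\alpha^p\le2$. Let $n$ be the number of marked indices in $S$, and let
\[
W=\sum_{\alpha\in S\text{ marked}}\frac{|x'_u(\alpha)-x'_v(\alpha)|^p}{\theta c_\alpha^p}.
\]
The conditional expectation of $W$ is $\|x'_u-x'_v\|_p^p$. If $n\le1$, then $W=|\xi(u)-\xi(v)|^p$. If $n\ge2$, then both quantities lie between $0$ and $n(2B)^p/\theta$. Since $\EE\,n(n-1)\le4\theta^2$, their expectations differ by at most $4\theta(2B)^p$. This is at most $\eta/3$ for small $\theta$.

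Finally, we round the values of $\xi$ to a sufficiently fine finite subset $\Sigma$ of the interval $[-\theta^{-1/p}B,\theta^{-1/p}B]$, at the cost of a further $\eta/3$.
\end{proof}

\begin{lemma}\label{lem:sampledim}
If $\cC$ is samplable, then $f_p^\eps$ is bounded on $\cC$ for all $p\in[1,\infty)$ and $\eps>0$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be given by Lemma~\ref{lem:alphabet} for $\eta=\eps^p/2$, and let $D=1+(\diam\Sigma)^p$. Consider $G\in\cC$, points $x_v$ in the unit ball of $\ell_p^N$, and the corresponding random map $\xi$. Let $\xi_1,\dots,\xi_k$ be an $(\eta/D)$-sample of $\xi$, where $k$ depends only on $\cC$, $p$, and $\eps$. Define
\begin{equation}\label{eq:phi}
\phi(v)=k^{-1/p}\bigl(\xi_1(v),\dots,\xi_k(v)\bigr).
\end{equation}
For every edge $uv$, the number $\|\phi(u)-\phi(v)\|_p^p=\EE|\xi_J(u)-\xi_J(v)|^p$ is within $\eta$ of $\EE|\xi(u)-\xi(v)|^p$, and hence within $\eps^p$ of $\|x_u-x_v\|_p^p$. The lemma follows, since $|a-b|^p\le|a^p-b^p|$ for $a,b\ge0$.
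\end{proof}

\section{Certificates of large approximate dimension}\label{sec:certificates}

Our first lower bound shows that the factor $\ln\Delta$ in Theorem~\ref{thm:degree} is needed.

\begin{lemma}\label{lem:complete}
For all $p\in[1,\infty]$ and $\eps\le1/4$, $f_p^\eps(K_n)\ge\log_7n$.
\end{lemma}
\begin{proof}
Place the vertices at the standard basis vectors. An approximation in $\ell_p^k$ consists of $n$ points at pairwise distances between $3/4$ and $9/4$. The open balls of radius $3/8$ around them are disjoint and lie in a ball of radius $21/8$. Comparing volumes gives $n\le7^k$.
\end{proof}

The next lemma implies the first part of Theorem~\ref{thm:expansion}.

\begin{lemma}\label{lem:dense}
Let $p\in[1,\infty]$ and $r,h\in\NN$. Suppose that $G$ contains an $r$-subdivision of a graph of average degree at least $4h$. Then $k=f_p^{1/(4r)}(G)$ satisfies $(40k)^{2k}\ge h$.
\end{lemma}
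\begin{proof}
By passing to a subgraph, we may assume that the subdivided graph $H$ is bipartite and has minimum degree at least $h$. Let $X$ and $Y$ be its sides, with $|X|\ge|Y|$. There are at least $h^{|X|}$ maps $\pi:X\to Y$ that send each vertex to one of its neighbors in $H$.

Given $\pi$, place each $b\in Y$ at the basis vector $e_b\in\RR^Y$, and each $a\in X$ at $e_{\pi(a)}$. Place the internal vertices of the path replacing $ab$ at $e_{\pi(a)}$ as well, and all other vertices of $G$ at the origin. Let $\phi$ be a $1/(4r)$-approximation in $\ell_p^k$. For $ab\in E(H)$, the distance $\|\phi(a)-\phi(b)\|_p$ is at most $1/4$ if $b=\pi(a)$, and lies in $[3/4,9/4]$ otherwise.

Round every coordinate of $\phi$ down to a multiple of $1/(8k)$, and call the result $\psi$. This changes each distance by at most $1/8$. So for $ab\in E(H)$ we have $b=\pi(a)$ if and only if $\|\psi(a)-\psi(b)\|_p<1/2$. Moreover, all coordinates of $\psi(a)-\psi(b)$ lie in $(-5/2,5/2)$. Thus $\pi$ is determined by the residues modulo $5$ of the coordinates of $\psi$ on $X\cup Y$. Each coordinate has $40k$ possible residues, so $h^{|X|}\le(40k)^{2k|X|}$.
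\end{proof}

\section{Graphs of bounded degree}\label{sec:degree}

A standard way to build a small sample is to halve a large one repeatedly, using colorings of low discrepancy (see~\cite{Matousek}). We let every vertex halve its own copy of the sample, and use Theorem~\ref{thm:selection} to keep the copies of adjacent vertices almost equal.

Let $\Omega$ be a finite set. For lists $\omega,\omega'\in\Omega^M$ and a function $F:\Omega\to[0,1]$, write
\[
\overline F(\omega)=\frac1M\sum_{j\in[M]}F(\omega(j))
\qquad\text{and}\qquad
h(\omega,\omega')=\frac1M\bigl|\{j\in[M]:\omega(j)\ne\omega'(j)\}\bigr|.
\]
In the next two lemmas, $G$ has maximum degree at most $\Delta\ge2$, each vertex $v$ has a set $\cF_v$ of at most $m$ functions from $\Omega$ to $[0,1]$, and $\Lambda=\ln(2\Delta+2m)$.

\begin{lemma}\label{lem:halving}
Let $M\ge\Lambda$ and $\tau=(\Lambda/M)^{1/3}$. For all lists $\omega_v\in\Omega^{2M}$, $v\in V(G)$, there are lists $\omega'_v\in\Omega^M$ such that
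\begin{enumerate}[(i)]
\item $|\overline F(\omega'_v)-\overline F(\omega_v)|\le\tau$ for all $v\in V(G)$ and $F\in\cF_v$, and
\item $h(\omega'_u,\omega'_v)\le h(\omega_u,\omega_v)+403\tau$ for all $uv\in E(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The \emph{tests} at $v$ are the following vectors in $[0,1]^{2M}$. For each $F\in\cF_v$ we take the vector with entries $F(\omega_v(i))$. For each neighbor $u$ of $v$ we take the indicator vector of $\{i:\omega_u(i)\ne\omega_v(i)\}$.

A vector $y\in\RR^M$ \emph{selects} the positions $s_y(1),\dots,s_y(M)$, where $s_y(j)=2j$ if $y(j)>0$ and $s_y(j)=2j-1$ otherwise. Let $K_v$ be the set of all $y$ such that
\begin{itemize}
\item for each test at $v$, its mean over the selected positions is within $\tau$ of its mean over all positions, and
\item at most $2\tau M$ coordinates of $y$ have absolute value at most $\tau$.
\end{itemize}
A standard Gaussian variable lies in $[-\tau,\tau]$ with probability at most $\tau$. Also, $\tau^2M\ge\Lambda$. By Hoeffding's inequality, $1-\gamma(K_v)\le(2\Delta+2m+1)e^{-2\Lambda}\le1/2$.

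Let $y_v\in K_v$ be given by Theorem~\ref{thm:selection}. Write $s_v=s_{y_v}$, and define $\omega'_v(j)=\omega_v(s_v(j))$. Then (i) holds by the definition of $K_v$.

Let $uv$ be an edge. If $s_u(j)\ne s_v(j)$, then $|y_v(j)|\le\tau$ or $|y_u(j)-y_v(j)|>\tau$. Hence there are at most $2\tau M+400\Lambda/\tau^2=402\tau M$ such indices $j$. For any other $j$, we have $\omega'_u(j)\ne\omega'_v(j)$ only if $\omega_u$ and $\omega_v$ differ at position $s_v(j)$. By the test at $v$ associated with $u$, this happens for at most $(h(\omega_u,\omega_v)+\tau)M$ indices $j$. This proves (ii).
\end{proof}

\begin{lemma}\label{lem:lists}
Let $\mu$ be a probability distribution on $\Omega$, let $0<\delta\le1$, and let $k\ge10^{10}\delta^{-3}\Lambda$ be an integer. Then there are lists $\omega_v\in\Omega^k$ such that $|\overline F(\omega_v)-\EE_\mu F|\le\delta$ for all $v\in V(G)$ and $F\in\cF_v$, and $h(\omega_u,\omega_v)\le\delta$ for all $uv\in E(G)$.
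\end{lemma}
\begin{proof}
For large $q$, there is a list of length $2^qk$ whose empirical distribution is within total variation distance $\delta/2$ of $\mu$. Give this list to every vertex, and apply Lemma~\ref{lem:halving} $q$ times. The values of $\tau$ add up to at most
\[
\sum_{i\ge0}\Bigl(\frac{\Lambda}{2^ik}\Bigr)^{1/3}\le5\Bigl(\frac\Lambda k\Bigr)^{1/3}\le\frac{\delta}{403},
\]
whatever the value of $q$. Both conclusions follow.
\end{proof}

To apply Lemma~\ref{lem:lists} to a random map $\xi:V(G)\to\Sigma$, we let $\Omega$ be the set of all maps $V(G)\to\Sigma$ and $\mu$ the distribution of $\xi$. From the resulting lists we define $\xi_1,\dots,\xi_k$ by letting $\xi_j(v)$ be the value at $v$ of the map $\omega_v(j)$. Observe that
\begin{equation}\label{eq:agree}
\text{if }\omega_u(j)=\omega_v(j),\text{ then the maps }\xi_j\text{ and }\omega_v(j)\text{ agree at }u.
\end{equation}

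\begin{lemma}\label{lem:degreesample}
For every $\Delta$, the class of graphs of maximum degree at most $\Delta$ is samplable.
\end{lemma}
\begin{proof}
Let $\cF_v$ consist of the indicator functions of all events that depend only on the values at $v$ and its neighbors. Then $m$ is bounded in terms of $\Delta$ and $|\Sigma|$. Let $Q$ be a clique and let $v\in Q$. The restriction of $\omega_v(J)$ to $Q$ is within total variation distance $\delta$ of $\xi|_Q$. By~\eqref{eq:agree}, it equals $\xi_J|_Q$ with probability at least $1-\Delta\delta$. So $\xi_1,\dots,\xi_k$ is a $(\Delta+1)\delta$-sample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The first part is Lemma~\ref{lem:JL}. For the second part, let $\eta$, $\Sigma$, $D$, and $\xi$ be as in the proof of Lemma~\ref{lem:sampledim}. Let $\cF_v$ consist of the functions $\sigma\mapsto|\sigma(u)-\sigma(v)|^p/D$, where $u$ ranges over the neighbors of $v$. Apply Lemma~\ref{lem:lists} with $m=\Delta$ and $\delta=\eta/(2D)$, so that $k=O_{p,\eps}(\ln\Delta)$ suffices. By~\eqref{eq:agree}, for every edge $uv$ the number $\EE|\xi_J(u)-\xi_J(v)|^p$ is within $2\delta D=\eta$ of $\EE|\xi(u)-\xi(v)|^p$. As before, the map~\eqref{eq:phi} has error at most $\eps$ on every edge.
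\end{proof}

\section{Clique-sums}\label{sec:sums}

Samples of two graphs can be glued along a clique at the price of a small error. In a long sequence of clique-sums these errors would accumulate, so we also need a way to cut such a sequence into short pieces.

For classes $\cA$ and $\cB$, let $\cA[\cB]$ be the class of graphs $G$ whose vertex set has a partition $X_0,X_1,\dots,X_s$, with $s\ge0$, such that $G[X_0]\in\cA$ and the following holds for each $i\in[s]$. We have $G[X_i]\in\cB$, and all neighbors of $X_i$ outside $X_i$ belong to a (possibly empty) clique $S_i\subseteq X_0$.

\begin{lemma}\label{lem:attach}
If $\cA$ and $\cB$ are samplable, then so is $\cA[\cB]$.
\end{lemma}
\begin{proof}
Given $\Sigma$ and $\eps$, let $k$ and $k'$ be the sample sizes for $\cA$ and $\cB$. Let $\xi$ be a random map on a graph $G$ as above, and let $\xi_1,\dots,\xi_k$ be an $\eps$-sample of $\xi|_{X_0}$. For $i\in[s]$ and $j\in[k]$, consider the distribution of $\xi|_{X_i}$ conditioned on $\xi|_{S_i}=\xi_j|_{S_i}$. If this event has probability zero, use any distribution instead. Let $\xi^i_{j,1},\dots,\xi^i_{j,k'}$ be an $\eps$-sample of it on $G[X_i]$.

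Define $\xi_{j,j'}$ to be $\xi_j$ on $X_0$ and $\xi^i_{j,j'}$ on each $X_i$. A clique $Q$ not contained in $X_0$ is contained in $S_i\cup X_i$ for some $i$. For uniformly random $(j,j')$, the distribution of the values on $S_i$ is correct up to $\eps$. Given $j$, the distribution of the values on $Q\cap X_i$ is within $\eps$ of the corresponding conditional distribution. Hence the $kk'$ maps $\xi_{j,j'}$ form a $2\eps$-sample of $\xi$.
\end{proof}

The next lemma is a form of Baker's shifting technique~\cite{Baker}.

\begin{lemma}\label{lem:shift}
Let $\cC$ be a class and let $w\in\NN$. Suppose that for every $r\ge2$ there is a samplable class $\cD_r$ with the following property. Each $G\in\cC$ has a vertex partition $V_1,\dots,V_r$ such that $G-V_i\in\cD_r$ for all $i\in[r]$, and each clique of $G$ meets at most $w$ parts. Then $\cC$ is samplable.
\end{lemma}
\begin{proof}
For each $i$, take an $\eps$-sample on $G-V_i$, all of the same size, and extend its maps to $V_i$ arbitrarily. Together, these $r$ samples form an $(\eps+w/r)$-sample on $G$.
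\end{proof}

The \emph{adhesion sets} of a tree-decomposition are the intersections of adjacent bags. For a class $\cC$ and an integer $a\ge0$, let $\cC_a$ be the class of graphs having a tree-decomposition in which every bag induces a member of $\cC$ and every adhesion set is a clique of size at most $a$. The layering in the following proof is essentially that of Dujmovi\'c, Morin, and Wood~\cite{DMW}.

\begin{lemma}\label{lem:sums}
If $\cC$ is samplable and closed under subgraphs, then $\cC_a$ is samplable for every $a\ge0$.
\end{lemma}
\begin{proof}
We use induction on $a$. The members of $\cC_0$ are disjoint unions of members of $\cC$, so let $a\ge1$. Since disjoint unions preserve samplability, it suffices to consider graphs $G\in\cC_a$ with a decomposition $(B_t)_{t\in V(T)}$ whose adhesion sets are all non-empty.

Root $T$. For a non-root node $t$, let $S_t$ be the intersection of $B_t$ with the bag of its parent. For the root, let $S_t=\emptyset$. The sets $B_t\setminus S_t$ partition $V(G)$, and every edge of $G$ has one end in $B_t\setminus S_t$ and the other in $B_t$, for some $t$.

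We assign \emph{levels} to the vertices from the root down. Let $m(t)=-1$ if $t$ is the root, and otherwise let $m(t)$ be the least level of a vertex in $S_t$. Give level $m(t)+1$ to all vertices of $B_t\setminus S_t$. By induction, all levels in $B_t$ belong to $\{m(t),m(t)+1\}$, and $m(t)-m(t')\in\{0,1\}$ whenever $t$ is a child of $t'$. In particular, every clique meets at most two levels.

A \emph{zone} is a maximal subtree $U$ of $T$ on which $m$ takes a constant value $m(U)$. The zones form a rooted tree. Let $X_U=\bigcup_{t\in U}(B_t\setminus S_t)$, and let $S_U=S_t$ for the top node $t$ of $U$. The sets $X_U$ partition $V(G)$, the vertices of $X_U$ have level $m(U)+1$, and $B_t\subseteq X_U\cup S_U$ for all $t\in U$. If $U$ has a parent zone $U'$, then $m(U)=m(U')+1$, so all vertices of $S_U$ have level $m(U)$. Thus, for each $t\in U$, the set $B_t\cap X_U$ consists exactly of the vertices of level $m(U)+1$ in $B_t$. This has two consequences.
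\begin{enumerate}[(1)]
\item If $U'$ is the parent of $U$, then $S_U\subseteq X_{U'}$. Every edge of $G$ lies within some $X_U$, or joins some $X_U$ to the clique $S_U$.
\item $G[X_U]\in\cC_{a-1}$. Indeed, the sets $B_t\cap X_U$, $t\in U$, form a tree-decomposition of $G[X_U]$. Each of its adhesion sets is of the form $S_t\cap X_U$, and $S_t$ contains a vertex of level $m(U)$, which is not in $X_U$.
\end{enumerate}

Let $\cT_1=\cC_{a-1}$ and $\cT_{i+1}=\cC_{a-1}[\cT_i]$. These classes are nested, and they are samplable by the induction hypothesis and Lemma~\ref{lem:attach}. Given $r\ge2$, let $V_i$ be the set of vertices whose level is congruent to $i$ modulo $r$. By (1) and (2), $G-V_i$ is a disjoint union of members of $\cT_{r-1}$. Lemma~\ref{lem:shift}, with $w=2$, completes the proof.
\end{proof}

\section{Finishing the proof}\label{sec:finish}

We need two results from structural graph theory. The \emph{torso} of a bag is obtained from the subgraph that it induces by turning each of its adhesion sets into a clique.

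\begin{theorem}[DeVos et al.~\cite{DeVos}]\label{thm:devos}
For all $c,r\ge2$ there is $w$ such that every graph $G$ with no $K_c$ minor has a vertex partition $V_1,\dots,V_r$ for which each $G-V_i$ has treewidth at most $w$.
\end{theorem}

\begin{theorem}[Grohe and Marx~\cite{GM}]\label{thm:GM}
For every $t$ there is $c$ such that every graph with no subdivision of $K_t$ has a tree-decomposition with adhesion sets of size at most $c$, in which each torso either has no $K_c$ minor or has at most $c$ vertices of degree greater than $c$.
\end{theorem}

\begin{theorem}\label{thm:sample}
For every $t$, the class of graphs with no subdivision of $K_t$ is samplable.
\end{theorem}
\begin{proof}
Let $c\ge2$ be given by Theorem~\ref{thm:GM}. For each $w$, the graphs with at most $w+1$ vertices are samplable by Lemma~\ref{lem:degreesample}. Every graph of treewidth at most $w$ is a subgraph of a graph obtained by gluing such graphs along cliques. So the graphs of treewidth at most $w$ are samplable, by Lemma~\ref{lem:sums}. By Theorem~\ref{thm:devos} and Lemma~\ref{lem:shift}, the graphs with no $K_c$ minor are samplable, since their cliques have fewer than $c$ vertices.

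Let $\cA$ be the class of graphs with at most $c$ vertices, and $\cB$ the class of graphs of maximum degree at most $c$. A graph with at most $c$ vertices of degree greater than $c$ becomes a member of $\cA[\cB]$ when these vertices are made pairwise adjacent. So such graphs are samplable, by Lemmas~\ref{lem:degreesample} and~\ref{lem:attach}.

Hence the class $\cC$ of graphs of the two kinds allowed as torsos in Theorem~\ref{thm:GM} is samplable. It is also closed under subgraphs. Every graph with no subdivision of $K_t$ is a subgraph of a member of $\cC_c$, and we are done by Lemma~\ref{lem:sums}.
\end{proof}

It remains to deal with $p=\infty$, where a direct argument works for all classes of bounded expansion. Given a linear order on $V(G)$, let $W_r(v)$ be the set of vertices $z$ for which there is a $v$--$z$ path with at most $r$ edges whose least vertex is $z$. Zhu~\cite{Zhu} proved that if $\cC$ has bounded expansion, then for every $r$ there is $c$ such that each graph in $\cC$ has an order with $|W_r(v)|\le c$ for all $v$.

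\begin{lemma}\label{lem:infty}
If $\cC$ has bounded expansion, then $f_\infty^\eps$ is bounded on $\cC$ for every $\eps>0$.
\end{lemma}
\begin{proof}
We may assume that $\eps\le1$. Let $r=\lceil3/\eps\rceil$. Let $G\in\cC$ be ordered so that $|W_{2r+1}(v)|\le c$ for all $v$, where $c$ depends only on $\cC$ and $\eps$. Color the vertices greedily with $c$ colors, so that the color of $v$ differs from that of every other vertex in $W_{2r+1}(v)$. For an edge $ab$, let $W(ab)=W_r(a)\cup W_r(b)$. If $z<z'$ both belong to $W(ab)$, then $z\in W_{2r+1}(z')$. So the vertices of $W(ab)$ have distinct colors.

Consider points $x_v$ in the unit ball of $\ell_\infty^N$, and let $d(ab)=\|x_a-x_b\|_\infty\le2$. Give each edge $e$ the length $d(e)+\eps$, and let $D$ be the resulting shortest-path distance. Then $D(a,b)=d(ab)+\eps$ for every edge $ab$, and every path of length at most $3$ has at most $r$ edges.

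Orient the edges arbitrarily. The \emph{type} of an edge $(a,b)$ is the set of all pairs
\[
\bigl(\text{color of }z,\ \lfloor D(a,z)/\eps\rfloor\bigr),\qquad z\in W(ab).
\]
Since $D(a,z)\le3(r+1)$ for these $z$, the number of types is bounded in terms of $c$ and $\eps$.

We claim that $D(a',b)\ge d(ab)$ whenever $(a,b)$ and $(a',b')$ have the same type. This is clear if $D(a',b)>3$. Otherwise, the least vertex $z$ of a shortest $a'$--$b$ path belongs to both $W(a'b')$ and $W(ab)$. It is the only vertex of its color in either set, so $|D(a,z)-D(a',z)|\le\eps$. Therefore
\[
D(a',b)=D(a',z)+D(z,b)\ge D(a,z)+D(z,b)-\eps\ge D(a,b)-\eps=d(ab),
\]
as claimed.

For each type $\tau$ that occurs, let $A_\tau$ be the set of tails of the edges of type $\tau$, and let $\phi_\tau(v)=\min\{3,D(v,A_\tau)\}$. On any edge $ab$, each $\phi_\tau$ changes by at most $d(ab)+\eps$. If $(a,b)$ has type $\tau$, then $\phi_\tau(a)=0$, and $\phi_\tau(b)\ge d(ab)$ by the claim. Thus $\phi=(\phi_\tau)_\tau$ has error at most $\eps$ on every edge.
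\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:expansion}]
Theorem~\ref{thm:expansion} follows from Lemmas~\ref{lem:dense} and~\ref{lem:infty}. For finite $p$, Theorem~\ref{thm:main} follows from Theorem~\ref{thm:sample} and Lemma~\ref{lem:sampledim}. For $p=\infty$, it follows from Lemma~\ref{lem:infty}, because the graphs with no subdivision of $K_t$ form a class of bounded expansion.
\end{proof}

\end{document}
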